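# Nodal circles of spherical harmonics and a question of Bourgain and Rudnick

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a circle on the round sphere $S^2$, other than a great circle, lies in the nodal set of only finitely many linearly independent Laplace eigenfunctions. This answers a question of Bourgain and Rudnick. It also proves the conjecture of Mangoubi and Weller Weiser that the harmonic functions vanishing on the cone $x^2+y^2=2z^2$ form a finite-dimensional space. The bound is uniform: a circle whose plane is at distance $\xi$ from the centre is nodal for at most $C(\log(3/\xi))^A$ eigenvalues. We adapt the method of Binyamini, Kiro, Kozma and Pila for counting Bessel zeros, and combine it with a lower bound for Galois orbits.

## 1. Introduction

Let $P_\ell$ be the Legendre polynomial, and let $P_\ell^m(x)=(1-x^2)^{m/2}P_\ell^{(m)}(x)$ for integers $0\le m\le\ell$. The eigenspace of $S^2$ with eigenvalue $\ell(\ell+1)$ has the basis $P_\ell^{|m|}(\cos\theta)e^{im\varphi}$, $|m|\le \ell$. So the eigenfunctions vanishing on the circle $\cos\theta=\xi$ are determined by the set
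$$\mathcal N(\xi)=\{(\ell,m):0\le m\le \ell,\ P_\ell^m(\xi)=0\}.$$
For the equator $\xi=0$ this set is infinite.

Bourgain and Rudnick [BR] proved that a curved arc on the standard flat torus $\mathbb T^2$ is nodal for only finitely many eigenvalues. They raised the corresponding question for the sphere: is $\mathcal N(\xi)$ finite when $0<\xi<1$? The question is also recorded as open in [MW] and [TZ].

### Previous results

- Mangoubi and Weller Weiser [MW] conjectured that the harmonic functions in the unit ball vanishing on $x^2+y^2=2z^2$ form a finite-dimensional space. Equivalently, $\mathcal N(1/\sqrt3)$ is finite. They showed that this set contains no pair with $m$ odd, and at most one pair for each even $m$.
- Greilhuber [G] proved finite-dimensionality for generic harmonic quadratic cones. This does not cover the circular cone.
- For $m=0$, Kadets and Mangoubi [KM] proved that finitely many $\ell$ occur. Deng proved Stieltjes' conjectures that at most one $\ell$ occurs [D1], and that $P_\ell$ is irreducible apart from a possible factor $x$ [D2].
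- Nguyen-Dang [N] extended irreducibility to $P_\ell^{(m)}$ for $\lfloor(\ell-m)/2\rfloor\ge\max(8m,M_0)$, with $M_0$ absolute. This is roughly the range $m\le \ell/17$. He also showed that all large pairs in $\mathcal N(1/\sqrt3)$ satisfy $23m>4(\ell-1)$.

These results leave the question open, even for $\xi=1/\sqrt3$.

### New results

**Theorem 1.** *There are absolute constants $A,C$ with the following property. Let $0<\xi<1$ and $\lambda=\log(3/\xi)$. Then*
$$\#\mathcal N(\xi)\le C\lambda^A .$$
*Moreover, if $\#\mathcal N(\xi)\ge2$, then every $(\ell,m)\in\mathcal N(\xi)$ satisfies*
$$\ell-m\le C\lambda^A,\qquad \ell\le C\xi^{-2}\lambda^A .$$

The condition $\#\mathcal N(\xi)\ge2$ is needed, since $\xi$ can be any zero of any $P_\ell^m$. The power $\xi^{-2}$ is optimal: for $\xi^2=1/(2m+3)$, both $(m+2,m)$ and $(3m+5,3m+2)$ lie in $\mathcal N(\xi)$.

**Corollary 2.** *Let $\Gamma\subset S^2$ be a circle that is not a great circle.*

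1. *The eigenfunctions vanishing on $\Gamma$ span a finite-dimensional space.*
2. *The harmonic functions in the unit ball vanishing on the cone over $\Gamma$ form a finite-dimensional space of polynomials. In particular, the conjecture of Mangoubi and Weller Weiser holds.*

Theorem 1 comes from comparing an upper bound with a lower bound.

**Theorem 3.** *There is an absolute $\delta>0$ such that, if $(\ell_1,m_1)\ne(\ell_2,m_2)$, then $P_{\ell_1}^{m_1}$ and $P_{\ell_2}^{m_2}$ have at most $N^{1-\delta}$ common zeros in $(0,1)$. Here $N=\max(\ell_1-m_1,\ell_2-m_2)$.*

**Theorem 4.** *There is an absolute $c>0$ such that every zero $\xi$ of $P_\ell^m$ with $0<|\xi|<1$ satisfies*
$$[\mathbb Q(\xi):\mathbb Q]\ge c\,\frac{n\log n}{\log \ell},\qquad n=\ell-m .$$

Theorem 4 also extends irreducibility in large degree to almost all orders.

**Corollary 5.** *If $\ell$ is sufficiently large and $0\le m\le \ell-\ell^{0.53}$, then $P_\ell^{(m)}$ is irreducible over $\mathbb Q$, after removing the factor $x$ when $\ell-m$ is odd.*

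We have not computed the constants, so we do not determine the exact dimension for the cone $x^2+y^2=2z^2$.

### Method

Binyamini, Kiro, Kozma and Pila [BKKP] remove the oscillation from Bessel functions to obtain a tame phase whose integer values mark the zeros. Relations among zeros then become integer points on a tame set. Functional transcendence shows that there are few such points, except at order $1/2$. They obtain sparsity rather than finiteness, because Bessel zeros have no Galois orbits to feed into the Pila–Zannier strategy [PZ].

Theorem 3 applies their idea to associated Legendre functions. We need uniformity in the order, so we use WKB phases whose derivatives are algebraic of bounded degree. We count integer points by their difference vectors, as Jarník [J] did. The exceptional order $1/2$ reappears in the last line of the proof.

Our zeros are algebraic, and Theorem 4 supplies the Galois orbits. The local estimates in its proof (Lemma 8) are versions of those of Deng [D2] and Nguyen-Dang [N]. The new point is a global height inequality that works for every ratio $m/\ell$. Theorem 4 already gives finiteness for each fixed $\xi$. Theorem 3 removes all dependence on the arithmetic of $\xi$.

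All constants implied by $O$, $\ll$ and $\asymp$ are absolute.

## 2. Location of the zeros

Let $n=\ell-m\ge1$. The polynomial $P_\ell^{(m)}$ is a multiple of the Jacobi polynomial $P_n^{(m,m)}$. Its $n$ zeros are simple, lie in $(-1,1)$, and are symmetric about $0$.

Put $D=(1-x^2)\,d/dx$, so that $D=d/ds$ for $x=\tanh s$. The function $Y=P_\ell^m$ satisfies
$$D^2Y+VY=0,\qquad V=\Lambda(1-x^2)-m^2=\Lambda(\tau^2-x^2), \tag{1}$$
where $\Lambda=\ell(\ell+1)$ and $\tau=\sqrt{1-m^2/\Lambda}$. Since $\Lambda\tau^2=n(\ell+m)+\ell$, we have
$$n/\ell\le\tau^2\le 3n/\ell,\qquad \Lambda\tau^4\asymp n^2. \tag{2}$$

**Lemma 6.** *(a) The zeros of $Y$ in $(-1,1)$ lie in $(-\tau,\tau)$.*

*(b) An interval of length $\sigma\tau$ contains $O(1+n\sqrt\sigma)$ of the zeros of $Y$ in $(0,1)$.*

*Proof.* (a) We may assume $m\ge1$. For $x\ge\tau$ we have $D^2(Y^2)=2(DY)^2-2VY^2\ge0$, and $Y\to0$ as $s\to\infty$. By convexity, a zero in $[\tau,1)$ would force $Y$ to vanish identically.

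(b) Let $m\ge1$. The function $v=\sqrt{\sin\theta}\,Y(\cos\theta)$ satisfies
$$v''+\Big((\ell+\tfrac12)^2-\frac{m^2-1/4}{\sin^2\theta}\Big)v=0 .$$
The coefficient is at most $\Lambda\tau^2+\frac12\ll n^2/\tau^2$. By Sturm comparison, the zeros are $\gg\tau/n$ apart in $\theta$. Since $1-x^2\ge1-x/\tau$ on $[0,\tau]$, a subinterval of length at most $\sigma\tau$ has $\theta$-length at most $2\tau\sqrt\sigma$. This proves (b) for $m\geq 1$. The case $m=0$ follows from the case $m=1$ by Rolle's theorem. ∎

## 3. Counting common zeros

For a nonzero rational function $f$, define
$$S(f)=\frac14D\Big(\frac{Df}{f}\Big)-\frac1{16}\Big(\frac{Df}{f}\Big)^2 .$$
This is unchanged when $f$ is multiplied by a constant. Where $f>0$, it equals $-f^{1/4}D^2(f^{-1/4})$.

The *marked points* of a nonzero rational function are its complex zeros and poles. The zero function has none.

**Lemma 7.** *Let $f\ne0$ and $u$ be rational functions of degree $O(1)$, and let $0<\rho\le1$. Suppose that $x\in[0,1]$ is at distance at least $\rho$ from their marked points, and that $|u(x)|\le\frac12$. Then, at $x$,*
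$$|S(f)|\ll\rho^{-2},\qquad |S(f(1+u))-S(f)|\ll|u|\rho^{-2}.$$

*Proof.* The logarithmic derivative $f'/f$ is a sum of $O(1)$ terms $\pm1/(x-z)$ with $z$ a marked point. Hence $|D^kf|\ll|f|\rho^{-k}$ for $k=1,2$, and likewise for $u$. This gives the first bound.

Put $\mu=Du/(1+u)$. Then $|\mu|\ll|u|\rho^{-1}$ and $|D\mu|\ll|u|\rho^{-2}$. The second bound follows from
$$S(f(1+u))-S(f)=\tfrac14D\mu-\tfrac1{16}\mu\,(2Df/f+\mu).\qquad∎$$

### Proof of Theorem 3

Write $Y_\nu=P_{\ell_\nu}^{m_\nu}$ for $\nu=1,2$, and use the subscript $\nu$ on the quantities of §2. Suppose there are $Z\ge1$ common zeros in $(0,1)$, and put $Q=N/Z\ge2$. It suffices to prove $N\le Q^K$ for an absolute constant $K$, since then $Z\le N^{1-1/K}$.

Assume instead that $N>Q^K$, with $K$ sufficiently large. Write $X\lesssim X'$, or $X=O^*(X')$, if $|X|\le Q^CX'$ for an absolute $C$ independent of $K$. Write $X\approx X'$ for positive quantities if this holds in both directions. We use this notation finitely many times. So any quantity shown to be $\lesssim1/N$ is as small as we wish, by the choice of $K$.

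Order the pairs so that $\tau:=\tau_1\le\tau_2$. The common zeros lie in $(0,\tau)$. Lemma 6(b), applied to $Y_2$, gives $N/Q\ll1+N\sqrt{\tau_1/\tau_2}$. Hence $\tau_2\approx\tau$. Also $N/Q\le n_\nu\le N$, so (2) gives
$$\Lambda_\nu\approx N^2\tau^{-4}. \tag{3}$$

**Step 1. Tame phases.** For each $\nu$ define rational functions
$$\Omega_{\nu,0}=V_\nu,\qquad \Omega_{\nu,k+1}=V_\nu-S(\Omega_{\nu,k}),\qquad u_{\nu,k}=\frac{\Omega_{\nu,k+1}}{\Omega_{\nu,k}}-1\qquad(0\le k\le3).$$
If $f$ has a double pole at infinity, then $S(f)\sim x^2/4$ there. So by induction every $\Omega_{\nu,k}$ has a double pole at infinity, and is in particular nonzero. All these functions have degree $O(1)$.

Remove from $(0,\tau)$ the points within $\rho=\tau Q^{-C_0}$ of a marked point of one of these functions. By Lemma 6(b), this removes $O(1+NQ^{-C_0/2})$ common zeros. For a large absolute $C_0$, and large $K$, that is fewer than $Z/2$. What remains is a union of $O(1)$ intervals. One of them, $I$, contains $M\gg N/Q$ common zeros $x_1<\dots<x_M$.

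On $I$ we have $V_\nu\approx N^2\tau^{-2}$, because $\tau_\nu$ is a marked point of $V_\nu$. Lemma 7 gives $u_{\nu,0}=-S(V_\nu)/V_\nu\lesssim N^{-2}$. For $k\ge1$,
$$u_{\nu,k}\Omega_{\nu,k}=S(\Omega_{\nu,k-1})-S\big(\Omega_{\nu,k-1}(1+u_{\nu,k-1})\big).$$
So Lemma 7 and induction give $u_{\nu,k}\lesssim N^{-2k-2}$. With $\Omega_\nu=\Omega_{\nu,3}$, we obtain on $I$
$$\Omega_\nu=V_\nu\big(1+O^*(N^{-2})\big),\qquad \Omega_\nu+S(\Omega_\nu)-V_\nu=-u_{\nu,3}\Omega_\nu\lesssim N^{-6}\tau^{-2}. \tag{4}$$

Define the phases
$$\Phi_\nu(x)=\frac1\pi\int_{x_1}^x\frac{\sqrt{\Omega_\nu(t)}}{1-t^2}\,dt .$$
By (1), the function $U_\nu=\Omega_\nu^{1/4}Y_\nu$ satisfies
$$\frac{d^2U_\nu}{d\Phi_\nu^2}+\pi^2(1+u_{\nu,3})U_\nu=0 .$$
By Sturm comparison, $\Phi_\nu$ increases by $1+O^*(N^{-8})$ between consecutive zeros of $Y_\nu$ in $I$. Thus the common zeros give integer points very close to the curve $(\Phi_1,\Phi_2)$.

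**Step 2. Many integer points force a nearly straight arc.** Let $a_s$ and $b_s$ be the numbers of zeros of $Y_1$ and $Y_2$ in $(x_s,x_{s+1}]$. They are positive integers, and $\sum_s(a_s+b_s)\le N$. So at least half of the indices $s$ have $a_s+b_s\ll Q$. Some vector $(a,b)$ with $a,b\ll Q$ therefore occurs for $\gg N/Q^3$ indices. Put $r=b/a$.

We claim that $r\ne1$. If $V_2>V_1$ on $(x_s,x_{s+1})$, Sturm comparison puts a zero of $Y_2$ strictly inside each of the $a_s$ gaps between zeros of $Y_1$. Then $b_s>a_s$. Similarly, $V_1>V_2$ implies $a_s>b_s$. Now $V_2-V_1$ is a nonzero polynomial of degree at most one in $x^2$, so it has at most one positive zero. Hence $a_s=b_s$ for at most one $s$. This proves the claim, and gives $r\approx1$ and $|r^2-1|\approx1$.

Put $w=\Omega_2/(r^2\Omega_1)-1$. Apply Cauchy's mean value theorem to $\Phi_1,\Phi_2$ on each interval $(x_s,x_{s+1})$ with $(a_s,b_s)=(a,b)$. Each such interval contains a point where
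$$|w|\le Q^{C_1}N^{-8}, \tag{5}$$
with $C_1$ absolute.

Since $w$ has degree $O(1)$, the subset of $I$ defined by (5) is a union of $O(1)$ intervals. One of them, $J$, contains $\gg N/Q^3$ of these points, and hence $\gg N/Q^3$ zeros of $Y_1$. By Lemma 6(b), $|J|\gtrsim\tau$.

**Step 3. The phases cannot be nearly proportional.** Given $O(1)$ complex points, $J$ has a subinterval of length $\gg|J|$ at distance $\gg|J|$ from them. We shrink $J$ in this way twice.

First avoid the marked points of $w$. Then Lemma 7 and (5) give $S(\Omega_2)-S(\Omega_1)\lesssim N^{-8}\tau^{-2}$. Subtracting the two cases of (4), and using (5), we get
$$(r^2-1)\Omega_1=V_2-V_1+O^*(N^{-6}\tau^{-2}).$$
Thus the polynomial $L=(V_2-V_1)/(r^2-1)$ satisfies $L/\Omega_1-1\lesssim N^{-8}$ on $J$.

Next avoid the marked points of $L/\Omega_1-1$. Lemma 7 and (4) now give, on $J$,
$$L-V_1\lesssim\tau^{-2},\qquad R:=L+S(L)-V_1\lesssim N^{-6}\tau^{-2}. \tag{6}$$

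Use the variable $y=x^2$. Then $J$ becomes a subinterval of $[0,\tau^2]$ of length $\gtrsim\tau^2$. Lagrange interpolation gives the following fact.

$(*)$ If a polynomial in $y$ of degree at most $3$ is bounded by $X$ on this interval, then its coefficient of $y^k$ is $\lesssim X\tau^{-2k}$. In particular, it is $\lesssim X$ on $[0,2\tau^2]$.

Apply $(*)$ to $L-V_1$, which is linear in $y$, and use (3). We obtain
$$L=\beta(T-y),\qquad \beta=\Lambda_1\big(1+O^*(N^{-2})\big),\qquad T=\tau^2\big(1+O^*(N^{-2})\big).$$
In particular, $\tau^2/2\le T\le2\tau^2$. Direct computation gives
$$S(L)=-\frac{5y(1-y)^2}{4(T-y)^2}-\frac{(1-y)(1-3y)}{2(T-y)} . \tag{7}$$

So $(T-y)^2R$ is a polynomial in $y$ of degree at most $3$, with value $-\frac54T(1-T)^2$ at $y=T$. By (6) and $(*)$, this value is $\lesssim N^{-6}\tau^2$. Hence $1-T\lesssim N^{-3}$. It follows that $\tau\asymp1$ and $\beta\lesssim N^2$.

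Evaluating $L$ at $y=1$ gives
$$m_1^2-m_2^2=(r^2-1)\beta(T-1)\lesssim N^{-1}.$$
The left side is an integer, so it vanishes, and $T=1$.

Now (7) reads $S(L)=y/4-1/2$. So $R$ is linear in $y$, with value $m_1^2-\frac14$ at $y=1$. By (6) and $(*)$,
$$m_1^2-\tfrac14\lesssim N^{-6}.$$
This is impossible for an integer $m_1$. ∎

## 4. The degree of a zero

Let $n=\ell-m\ge2$. Write
$$n=2j+\varepsilon,\quad \varepsilon\in\{0,1\},\qquad i=m+j,\qquad B_k=\frac{(2k+\varepsilon)!}{k!^2},\qquad x=2t-1 .$$
By [S, (4.3.2)], $P_n^{(m,m)}(x)$ is the coefficient of $z^n$ in
$$(1+tz)^\ell(1+(t-1)z)^\ell=\big(1+xz+(t^2-t)z^2\big)^\ell .$$
Expanding, we obtain the Holt–Ille form used in [MW]:
$$H(t):=\frac{i!\,j!}{\ell!}P_n^{(m,m)}(x)=\sum_{k=0}^j\frac{\binom ik\binom jk}{B_k}\,x^{2k+\varepsilon}(t^2-t)^{j-k}. \tag{8}$$
We write $H'=dH/dt$ and $H_x=dH/dx$. The Jacobi equation is
$$(1-x^2)H_{xx}-2(m+1)xH_x+n(n+2m+1)H=0. \tag{9}$$

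For a prime $p$, put $e_p=\lfloor\log_p(2\ell)\rfloor$. Let $p^{\gamma_p}$ be the $p$-adic Gauss norm of $H(t)$, that is, the largest $p$-adic absolute value of a coefficient. Define
$$\kappa_p=e_p+\gamma_p-v_p(B_i)-v_p(B_j).$$
For $k\le i$, Legendre's formula writes $v_p(B_k)$ as a sum of $e_p$ terms, each equal to $0$ or $1$. So (8) gives
$$\gamma_p\le e_p,\qquad \kappa_p\le2e_p. \tag{10}$$

### 4.1. Local estimates

**Lemma 8.** *Let $H(\alpha)=0$ and $\xi=2\alpha-1$. Let $|\cdot|_p$ be any extension of the $p$-adic absolute value to $\mathbb Q(\alpha)$.*

*(a) In the real absolute value, $|H'(\alpha)|\ge4^{-j}$.*

*(b) For every $p$, we have $|H'(\alpha)|_p\ge p^{-\kappa_p}\max(1,|\alpha|_p)^{n-1}$.*

*(c) If $p>j$ is odd and $|\alpha|_p=|1-\alpha|_p=|\xi|_p=1$, then $|H'(\alpha)|_p=p^{\gamma_p}$.*

*Proof.* (a) Put $E=(1-x^2)H_x^2+n(n+2m+1)H^2$. By (9), $E_x=(4m+2)xH_x^2$. So $E$ is smallest at $x=0$, where it is at least $16^{-j}$ by (8). Now evaluate $E$ at $\xi$.

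(b) Let $G(t)=t^m(1-t)^mH(t)/(t-\alpha)$, a polynomial over $\mathbb Q(\alpha)$, and let $W=\int_0^1G\,dt$. For $F(t)=P_n^{(m,m)}(2t-1)$, the formula for the Gauss–Jacobi weights [S, (15.3.1)] states that
$$\int_0^1\frac{t^m(1-t)^mF(t)}{(t-\alpha)F'(\alpha)}\,dt=\frac{\ell!^2}{n!\,(\ell+m)!}\cdot\frac1{\alpha(1-\alpha)F'(\alpha)^2}.$$
Since $\ell+m=2i+\varepsilon$, this becomes
$$\alpha(1-\alpha)H'(\alpha)\,W=\frac1{B_iB_j}. \tag{11}$$

The polynomial $(t^n-\alpha^n)/(t-\alpha)$ has degree $n-1$, so orthogonality gives $\alpha^nW=\int_0^1t^nG\,dt$. Both $G$ and $t^nG$ have degree at most $2\ell-1$. By multiplicativity, both have Gauss norm $p^{\gamma_p}/\max(1,|\alpha|_p)$.

Integrate term by term, using $G$ if $|\alpha|_p\le1$ and $t^nG$ otherwise. This gives
$$|W|_p\le p^{e_p+\gamma_p}\max(1,|\alpha|_p)^{-n-1}.$$
Combine this with (11) and $|\alpha(1-\alpha)|_p\le\max(1,|\alpha|_p)^2$.

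(c) Since $p$ is odd, the Gauss norms in $x$ and in $t$ agree. The reduction of $p^{\gamma_p}H$ modulo $p$ is a nonzero polynomial in $x$ of degree at most $n$. It is even or odd, and it satisfies (9).

Its roots $\bar\xi$ and $-\bar\xi$ are distinct and have the same multiplicity $\mu$. So $\mu\le j<p$. If $\mu\ge2$, the coefficient of $(x-\bar\xi)^{\mu-2}$ in (9) gives $(1-\bar\xi^2)\mu(\mu-1)=0$, which is false. Hence $\mu=1$, and $p^{\gamma_p}H'(\alpha)$ is a unit. ∎

For large primes the exponents can be computed exactly. Let $\chi(y)=1$ if the fractional part of $y$ is less than $\frac12$, and $\chi(y)=0$ otherwise.

**Lemma 9.** *Let $\sqrt{2\ell}<p\le2\ell$, and put $\chi_k=\chi\big((k+\varepsilon/2)/p\big)$. Then*
$$\gamma_p=(1-\chi_i)(1-\chi_j),\qquad \kappa_p=\chi_i\chi_j .$$
*Also, $\gamma_p\ge0$ for every odd $p$, and $\gamma_p=0$ for $p>n$.*

*Proof.* For odd $p$, the polynomials $x^{2k+\varepsilon}(t^2-t)^{j-k}$ are linearly independent modulo $p$, because they have distinct orders at $x=0$. Hence
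$$\gamma_p=\max_{0\le k\le j}\Big(v_p(B_k)-v_p\tbinom ik-v_p\tbinom jk\Big).$$
The term $k=0$ is zero, and $p\nmid B_k$ for $k\le j$ when $p>n$. This proves the last sentence of the lemma.

In the stated range, $e_p=1$ and $v_p(B_k)=1-\chi_k$ for $k\le i$. So $\gamma_p=1$ exactly when some $k\le j$ has $\chi_k=0$ and $p\nmid\binom ik\binom jk$.

By Lucas' theorem, such a $k$ has least residue modulo $p$ at most those of $i$ and $j$. This forces $\chi_i=\chi_j=0$. Conversely, if $\chi_i=\chi_j=0$, the smaller of the least residues of $i$ and $j$ is such a $k$. This gives the formula for $\gamma_p$, and the formula for $\kappa_p$ follows. ∎

### 4.2. An integral inequality

**Lemma 10.** *For every real $r\ge1$,*
$$\mathcal L(r):=\int_1^\infty\chi(y)\chi(ry)\frac{dy}{y^2}-\int_{1/2}^1\big(1-\chi(ry)\big)\frac{dy}{y^2}\le0.21 .$$

*Proof.* Put $q(b)=\int_b^\infty\chi(y)y^{-2}dy$ and $\mathcal M(r)=r\,q(r/2)-1$. Then
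$$\mathcal L(r)=\mathcal M(r)-\int_1^\infty(1-\chi(y))\chi(ry)\frac{dy}{y^2}\le\mathcal M(r). \tag{12}$$
We have $q(1)=2-2\log2=0.6137\ldots$. For every integer $k\ge1$,
$$q(k)=\sum_{s\ge k}\frac1{s(2s+1)}\le\sum_{s\ge k}\frac1{2(s-\frac14)(s+\frac34)}=\frac{2}{4k-1}.$$

On $[2k-1,2k]$, the function $\mathcal M(r)=rq(k)-1$ is increasing. On $[2k,2k+1]$, the function $\mathcal M(r)=1-r(1/k-q(k))$ is decreasing. Also $\mathcal M(2k)\le1/(4k-1)$. Therefore:

- on $[1,1.9]$, we have $\mathcal M\le1.9\,q(1)-1<0.17$;
- on $[2.1,3]$, we have $\mathcal M\le1-2.1(1-q(1))<0.19$;
- on $[3,\infty)$, we have $\mathcal M\le1/7$.

Finally, let $1.9\le r\le2.1$. Then $\mathcal M(r)\le\mathcal M(2)<0.228$. For $8/5<y<5/3$ we have $\chi(y)=0$ and $3<ry<3.5$. So the integral in (12) is at least $\frac58-\frac35=0.025$, and $\mathcal L(r)<0.203$. ∎

### 4.3. Proof of Theorem 4

Let $\xi\ne0$ be a zero of degree $d$, with conjugates $\xi_1,\dots,\xi_d\in(-\tau,\tau)$. Let $g\in\mathbb Z[t]$ be the primitive minimal polynomial of $\alpha=(1+\xi)/2$. Let $a>0$ be its leading coefficient, and put $h=d^{-1}\log a$.

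**Lower bounds for $h$.** The numbers
$$|2^dg(\tfrac12)|=a\prod_s|\xi_s|,\qquad |g(0)g(1)|=a^2\prod_s\frac{1-\xi_s^2}{4}$$
are positive integers. So the $\xi_s^2$ have geometric mean at least $e^{-2h}$, and the $1-\xi_s^2$ have geometric mean at least $4e^{-2h}$. The two arithmetic means add up to $1$. Hence
$$2h\ge\log5. \tag{13}$$
The first geometric mean is at most $\tau^2$, so (2) also gives
$$2h\ge\log\frac{\ell}{3n}. \tag{14}$$

**An upper bound for $h$.** Suppose $j\ge2$. The nonzero integer
$$\Delta=a\cdot g(0)\cdot g(1)\cdot2^dg(\tfrac12)$$
satisfies $|\Delta|\le a^4$. So it has at most $4dh/\log j$ prime factors greater than $j$.

If $p\nmid\Delta$, then $\alpha$, $1-\alpha$ and $\xi$ are $p$-integral and their norms are $p$-adic units. So they are units at every place above $p$.

Apply the product formula to $H'(\alpha)\ne0$, averaging over the $d$ embeddings at each place of $\mathbb Q$. Use Lemma 8(a) at the real place, Lemma 8(c) at the primes $p>j$ not dividing $\Delta$, and Lemma 8(b) at all other primes. By Gauss's lemma, the averages of $\log\max(1,|\alpha|_p)$ sum to $h$. We obtain
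$$(n-1)h\le j\log4+\Sigma+\sum_{p>j,\ p\mid\Delta}(\kappa_p+\gamma_p)\log p,$$
where
$$\Sigma=\sum_{p\le j}\kappa_p\log p-\sum_{p>j}\gamma_p\log p .$$
By (10), $(\kappa_p+\gamma_p)\log p\le3\log(2\ell)$. Therefore
$$\Big(n-1-\frac{12d\log(2\ell)}{\log j}\Big)h\le j\log4+\Sigma. \tag{15}$$

**Comparison.** Suppose the theorem is false. Then there is a sequence of zeros along which $d\log\ell/(n\log n)\to0$. Since $\ell\ge n$, this forces $n\to\infty$. Dividing (15) by $j$ gives
$$(2-o(1))\,h\le\log4+\Sigma/j. \tag{16}$$
Passing to a subsequence, we may assume $i/j\to r\in[1,\infty]$.

*Case $r=\infty$.* By (10), Lemma 9 and Chebyshev's bound,
$$\Sigma\le2\pi(j)\log(2\ell)\ll \frac{j\log(2\ell)}{\log j}.$$
So (16) gives
$$h\ll1+\frac{\log(2\ell/j)}{\log j}=o\big(\log(\ell/j)\big).$$
This contradicts (14).

*Case $r<\infty$.* Now $\ell\ll j$. The primes $p\le\sqrt{2\ell}$ contribute at most $2\sqrt{2\ell}\log(2\ell)=o(j)$ to $\Sigma$. For $j<p\le n$ we have $\chi_j=0$. So Lemma 9 gives
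$$\Sigma\le\sum_{\sqrt{2\ell}<p\le j}\chi_i\chi_j\log p-\sum_{j<p\le n}(1-\chi_i)\log p+o(j).$$

Fix $\eta>0$. The primes $p<\eta j$ contribute $O(\eta j)$. For $p\ge\eta j$, the coefficients of $\log p$ are step functions of $p/j$ with boundedly many jumps, and the positions of the jumps converge along our sequence.

Apply the prime number theorem, substitute $y=j/p$, and let $\eta\to0$. This gives $\limsup\Sigma/j\le\mathcal L(r)$. By (13), (16) and Lemma 10,
$$\log5\le\log4+0.21 .$$
But $\log(5/4)=0.2231\ldots$, a contradiction. ∎

## 5. Proofs of the main results

**Proof of Theorem 1.** We may assume $\#\mathcal N(\xi)\ge2$. Take any two distinct pairs in $\mathcal N(\xi)$, numbered so that $N=n_1\ge n_2\ge2$. By Lemma 6(a) and (2),
$$\ell_\nu\le3n_\nu\,\xi^{-2}\qquad(\nu=1,2). \tag{17}$$

Let $d=[\mathbb Q(\xi):\mathbb Q]$. Every conjugate of $\xi$ is a nonzero common root of $P_{\ell_1}^{(m_1)}$ and $P_{\ell_2}^{(m_2)}$. Their absolute values give at least $d/2$ common zeros in $(0,1)$. Theorems 3 and 4 yield
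$$c\,\frac{N\log N}{\log\ell_1}\le d\le2N^{1-\delta}.$$
With (17), this gives $N^\delta\ll\log N+\lambda$. Hence $N\ll\lambda^{1/\delta}$, and (17) gives $\ell_\nu\ll\xi^{-2}\lambda^{1/\delta}$.

It remains to count the pairs. For fixed $n$, each positive zero of $P_n^{(m,m)}$ is strictly decreasing in $m$ [S, §6.21]. So at most $n/2$ pairs in $\mathcal N(\xi)$ have $\ell-m=n$. Summing over $n\ll\lambda^{1/\delta}$ gives $\#\mathcal N(\xi)\ll\lambda^{2/\delta}$. Take $A=2/\delta$. ∎

**Proof of Corollary 2.** After a rotation, $\Gamma=\{\cos\theta=\xi\}$ with $0<\xi<1$. An eigenfunction $\sum_{|m|\le\ell}c_mP_\ell^{|m|}(\cos\theta)e^{im\varphi}$ vanishes on $\Gamma$ exactly when $c_mP_\ell^{|m|}(\xi)=0$ for all $m$. So these eigenfunctions span a space of dimension at most $2\,\#\mathcal N(\xi)$.

A harmonic function in the ball is a sum of homogeneous harmonic polynomials. Suppose it vanishes on the cone over $\Gamma$. Restricting to each ray of the cone shows that every homogeneous component vanishes on $\Gamma$. These components restrict to eigenfunctions on $S^2$, so part 2 follows from part 1. ∎

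**Proof of Corollary 5.** Put $n=\ell-m\ge\ell^{0.53}$. By [BHP], the interval $[X-X^{0.525},X]$ contains a prime for all large $X$. So there is a prime $p$ with $\ell+m<p\le\ell+m+O(\ell^{0.525})$. For large $\ell$ we have $\ell<p<2\ell$. The even number $q=2\ell+1-p$ satisfies $n-o(n)\le q\le n$.

Consider the expansion
$$2^\ell P_\ell^{(m)}(x)=\sum_{0\le k\le n/2}(-1)^k\frac{(2\ell-2k)!}{k!\,(\ell-k)!\,(n-2k)!}\,x^{n-2k}.$$
The $k$-th coefficient has $p$-adic valuation $1$ if $2k<q$, and $0$ otherwise. So the Newton polygon has an edge of width $q$ and height $1$. This gives an irreducible factor of degree $q$ over $\mathbb Q_p$, and hence one of degree at least $q$ over $\mathbb Q$.

Any other irreducible factor over $\mathbb Q$ has degree $o(n)$. By Theorem 4, every nonzero root has degree at least $0.53\,cn$. So for large $\ell$ the only other possible factor is $x$. ∎
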